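# A Banach space with a separating polynomial and no $C^4$-smooth norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable superreflexive Banach space that has a $C^\infty$-smooth bump function but no equivalent four times Fréchet differentiable norm. This answers negatively, for every $k\ge4$ and for $k=\infty$, the question whether a separable Banach space with a $C^k$ bump has a $C^k$ norm. The space has a 1-unconditional basis, and the fourth power of its norm is within a factor $1+\varepsilon$ of a polynomial. Nevertheless, it has no convex separating polynomial of any degree. It belongs to an explicit family $X_s$, defined by Riesz energies for the rank metric, and $X_s$ has a $C^\infty$ renorming exactly when $s\le\log_23$.

## 1. Introduction

All spaces are real, and all polynomials are continuous. A *bump* is a function with bounded nonempty support. A polynomial $P$ on $X$ is *separating* if $P(0)=0$ and $P\ge1$ on the unit sphere.

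Following Deville, Gonzalo and Jaramillo [4], we call $f$ *$T^4$-smooth* on an open set if at every point $x$ of that set
$$f(x+h)=f(x)+T_1(h)+T_2(h)+T_3(h)+T_4(h)+o(\|h\|^4),$$
where the $T_j$ are $j$-homogeneous polynomials depending on $x$. Every four times Fréchet differentiable function is $T^4$-smooth. Smoothness of a norm means smoothness away from $0$.

### The problem and previous results

A $C^k$ norm gives a $C^k$ bump. A basic problem of renorming theory is whether the converse holds for separable spaces when $k>1$. It is recorded, for example, in the introduction of Haydon's paper [9]; see [3] for background. The main known results are the following.

* For $k=1$ the converse holds: both properties are equivalent to separability of $X^*$ [3, Chapter II].
* A space with a bump whose derivative is Lipschitz has an equivalent norm whose derivative is Lipschitz on the sphere. In particular it is superreflexive (Fabian, Whitfield and Zizler [6]; see [3, Section V.3]).
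* The best orders of smoothness of bumps and of norms agree for $L_p$ (Bonic and Frampton [1]) and for $L_p(L_q)$ [4]. Whenever one of these spaces has a $C^\infty$ bump, it has a convex separating polynomial.
* A space not containing $c_0$ has a $C^\infty$ bump if and only if it has a separating polynomial (Deville [2]; see also [5]). A convex homogeneous separating polynomial gives an equivalent polynomial norm [7], which is real-analytic. The general methods for producing separating polynomials do not give convexity.
* If a separable space has one $C^k$ norm, then every equivalent norm can be approximated by $C^k$ norms (Hájek and Talponen [8]).
* Without separability the converse fails. Haydon [10] found spaces of continuous functions on trees with a $C^\infty$ bump and no Gâteaux smooth renorming. These spaces contain $c_0$.

To my knowledge, no separable counterexample was known for any $k$.

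### New results

**Theorem 1.** *For every $\varepsilon>0$ there is a separable superreflexive Banach space $X$ with a 1-unconditional basis and the following properties.*

**(a)** *There is a 4-homogeneous polynomial $P$ on $X$ with*
$$\|x\|^4\le P(x)\le(1+\varepsilon)\|x\|^4\qquad(x\in X).$$
*In particular, $X$ has a $C^\infty$ bump each of whose derivatives is bounded.*

**(b)** *No equivalent norm on $X$ is $T^4$-smooth, and $X$ has no convex separating polynomial of any degree.*

**(c)** *Let $U\subset X$ be nonempty, bounded, open and convex. If $f:\overline U\to\mathbb R$ is continuous, convex, and $T^4$-smooth on $U$, then*
$$\inf_{\partial U}f=\inf_{\overline U}f.$$

Thus the problem has a negative answer for all $4\le k\le\infty$. The cases $k=2,3$ are not settled here; see Section 6.

The space is explicit. Let $M_n$ be the finite set of $n\times n$ matrices over the field with $2^n$ elements. For $s>0$ and a sequence $x=(x_n)$ of functions $x_n:M_n\to\mathbb R$, put
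$$P_s(x)=\sum_{n=1}^\infty\ \sum_{A,B\in M_n}\frac{x_n(A)^2\,x_n(B)^2}{\bigl(1+\operatorname{rank}(A-B)\bigr)^s},\qquad X_s=\{x:P_s(x)<\infty\}.\tag{1}$$

**Theorem 2.** *For every $s>0$, the set $X_s$ is a Banach space under a norm comparable to $P_s^{1/4}$, and $P_s$ is a separating polynomial on it. The following are equivalent:*

1. *$s\le\log_23$;*
2. *$P_s$ is convex;*
3. *$X_s$ has a convex separating polynomial;*
4. *$X_s$ has an equivalent real-analytic norm;*
5. *$X_s$ has an equivalent $T^4$-smooth norm.*

### Method and credit

On every metric space, the kernel $(1+d)^{-s}$ satisfies the Cauchy–Schwarz inequality for positive measures up to the factor $2^s$. This makes $P_s^{1/4}$ comparable to a norm.

A smooth renorming would produce, asymptotically, a convex quartic form comparable to $P_s$. After symmetrization, its coefficients $b(r)$ depend only on the distance $r$. Convexity forces $b(r)\le3b(2r)$, which is incompatible with decay of order $r^{-s}$ when $2^s>3$.

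The use of Stegall's variational principle to find a nondegenerate Taylor polynomial comes from [4], as does the passage to a limit along finite-dimensional summands. Symmetrization of smooth functions and polynomials goes back to Nemirovskii and Semenov [13]. Inequalities of the type in Lemma 3 belong to the potential theory of quasi-metric kernels (compare [11]), and no novelty is claimed for that lemma.

The main argument uses one nonelementary result.

**Stegall's variational principle** ([15]; see [14, Chapter 5]). *Let $K$ be a nonempty closed bounded convex subset of a reflexive space $X$. Let $g:K\to\mathbb R$ be lower semicontinuous and bounded below. Then there are $\ell\in X^*$ of arbitrarily small norm such that $g+\ell$ attains its minimum on $K$.*

## 2. Riesz energy on a finite metric space

Fix $s>0$ and set
$$k(t)=(1+t)^{-s},\qquad\kappa=2^s,\qquad\delta=\max\{\kappa-3,0\},\qquad\Lambda=1+8\kappa^2\delta.$$
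Let $(M,d)$ be a finite metric space. Products of functions on $M$ are taken pointwise. For $u,v,x\in\mathbb R^M$ define
$$I(u,v)=\sum_{i,j\in M}k\bigl(d(i,j)\bigr)u_iv_j,\qquad P(x)=I(x^2,x^2).$$
The symmetric bilinear form $I$ need not be positive semidefinite. All constants in this section are independent of $M$.

**Lemma 3.** *If $u,v\ge0$, then*
$$2I(u,v)\le\kappa\bigl(I(u,u)+I(v,v)\bigr)\tag{2}$$
*and*
$$I(u,v)\le\kappa\,I(u,u)^{1/2}I(v,v)^{1/2}.\tag{3}$$

*Proof.* By continuity we may assume that $u$ and $v$ are strictly positive. For $r\ge0$ let $B(i,r)$ be the closed ball, and put
$$J_r(u,v)=\sum_{d(i,j)\le r}u_iv_j,\qquad U_i=\sum_{l\in B(i,2r)}u_l,\qquad V_j=\sum_{l\in B(j,2r)}v_l.$$
If $j\in B(i,r)$, then $B(i,r)\subset B(j,2r)$, so $V_j\ge\sum_{l\in B(i,r)}v_l$. This and the symmetric statement give
$$\sum_{j\in B(i,r)}\frac{v_j}{V_j}\le1\quad\text{for every }i,\qquad\sum_{i\in B(j,r)}\frac{u_i}{U_i}\le1\quad\text{for every }j.$$
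Since $2\le t+1/t$ for $t>0$,
$$2J_r(u,v)\le\sum_{d(i,j)\le r}u_iv_j\Bigl(\frac{U_i}{V_j}+\frac{V_j}{U_i}\Bigr)\le\sum_iu_iU_i+\sum_jv_jV_j=J_{2r}(u,u)+J_{2r}(v,v).$$
Integrate over $r\in(0,\infty)$ against the positive measure $-k'(r)\,dr$. The result is
$$2I(u,v)\le\sum_{i,j}k\bigl(d(i,j)/2\bigr)(u_iu_j+v_iv_j).$$
As $k(t/2)\le\kappa k(t)$, this proves (2). For (3), apply (2) to $\lambda u$ and $v/\lambda$ and minimize over $\lambda>0$. ∎

**Lemma 4.** *For all $x,y,z,w,h\in\mathbb R^M$,*
$$|I(xy,zw)|\le\kappa\bigl(P(x)P(y)P(z)P(w)\bigr)^{1/4}\tag{4}$$
*and*
$$D^2P(x)(h,h)\ge-4\delta\,I(x^2,h^2).\tag{5}$$
*In particular, $P$ is convex if $\kappa\le3$.*

*Proof.* The ordinary Cauchy–Schwarz inequality, applied to the sum over pairs $(i,j)$, gives
$$|I(xy,zw)|\le I(x^2,z^2)^{1/2}I(y^2,w^2)^{1/2}.$$
So (4) follows from (3).

Expanding $P$ gives
$$\tfrac12\bigl(P(x+h)+P(x-h)\bigr)-P(x)=2I(x^2,h^2)+4I(xh,xh)+P(h).\tag{6}$$
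Hence $\frac14D^2P(x)(h,h)=I(x^2,h^2)+2I(xh,xh)$.

Let $u$ and $v$ be the positive and negative parts of $xh$, and put $S=I(u,u)+I(v,v)$. Since $x_i^2h_j^2+x_j^2h_i^2\ge2|x_ih_i||x_jh_j|$,
$$I(x^2,h^2)\ge I(|xh|,|xh|)=S+2I(u,v)\ge S\ge0.$$
Also $I(xh,xh)=S-2I(u,v)$. Using (2), we obtain
$$\tfrac14D^2P(x)(h,h)\ge3S-2I(u,v)\ge(3-\kappa)S\ge-\delta\,I(x^2,h^2).\qquad∎$$

Since $P(x)\ge\sum_ix_i^4$, the set $\{P\le1\}$ is a compact symmetric neighbourhood of $0$. Let $\|\cdot\|_M$ be the norm whose unit ball is $\operatorname{conv}\{P\le1\}$. Both $P$ and this norm are invariant under changes of sign of the coordinates and under isometries of $M$.

**Lemma 5.** *For all $x\in\mathbb R^M$,*
$$\|x\|_M^4\le P(x)\le\Lambda\|x\|_M^4.$$

*Proof.* The first inequality follows from the definition and homogeneity. For the second, put
$$\nu(x)=\sup\bigl\{I(x^2,v)^{1/2}:v\ge0,\ I(v,v)\le1\bigr\}.$$
This is a supremum of weighted Euclidean seminorms. The choice $v=x^2/P(x)^{1/2}$ and inequality (3) give
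$$P(x)^{1/2}\le\nu(x)^2\le\kappa P(x)^{1/2}.$$
Thus $\nu$ is a norm. By its definition,
$$I(z^2,h^2)\le\nu(z)^2P(h)^{1/2}\le\nu(z)^2\nu(h)^2.$$

Let $x=\sum_j\lambda_jy_j$ be a convex combination with $P(y_j)\le1$, and put $h_j=y_j-x$. Every point $z$ of the segment $[x,y_j]$ satisfies $\nu(z)^2\le\kappa$, and $\nu(h_j)^2\le4\kappa$. By (5), $D^2P(z)(h_j,h_j)\ge-16\kappa^2\delta$ on this segment. Taylor's formula gives
$$1\ge P(y_j)\ge P(x)+DP(x)h_j-8\kappa^2\delta.$$
Average with the weights $\lambda_j$. Since $\sum_j\lambda_jh_j=0$, we get $P(x)\le\Lambda$. ∎

## 3. The spaces $X_s$

Give $M_n$ the metric $d(A,B)=\operatorname{rank}(A-B)$. Let $I_n$ be the corresponding bilinear form, and let $E_n=(\mathbb R^{M_n},\|\cdot\|_{M_n})$.

By Lemma 5, the set $X_s$ in (1) is the $\ell_4$-sum of the spaces $E_n$. We give it the norm
$$\|x\|=\Bigl(\sum_n\|x_n\|_{M_n}^4\Bigr)^{1/4},$$
and regard each $E_n$ as a subspace. Then $X_s$ is separable and reflexive, its coordinate vectors form a 1-unconditional basis, and
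$$\|x\|^4\le P_s(x)\le\Lambda\|x\|^4.\tag{7}$$

By (4), Lemma 5 and Hölder's inequality, the 4-linear form $\sum_nI_n(x_ny_n,z_nw_n)$ has norm at most $\kappa\Lambda$. Its restriction to the diagonal is $P_s$. Thus $P_s$ is a continuous 4-homogeneous separating polynomial.

We need two properties of the rank metric. The first is classical.

**Lemma 6.**

*(i) If $d(A,B)=d(A',B')$, then some isometry of $M_n$ maps $A$ to $A'$ and $B$ to $B'$.*

*(ii) Let $r\ge1$ be an integer with $2r\le n$. There are sets $\mathcal A,\mathcal B\subset M_n$, each with $m_n=2^n-1$ elements, such that:*

* *distinct points of $\mathcal A$ are at distance $2r$, and so are distinct points of $\mathcal B$;*
* *every point of $\mathcal A$ is at distance $r$ from every point of $\mathcal B$.*

*Proof.* (i) Matrices of equal rank are equivalent, so $G(A-B)H=A'-B'$ for some invertible $G,H$. Use the isometry $Z\mapsto G(Z-B)H+B'$.

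(ii) For nonzero field elements $a,b$ put
$$A_a=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\qquad B_b=\begin{pmatrix}0&b\\b^{-1}&0\end{pmatrix}.$$
If $a\ne a'$, then $A_a-A_{a'}$ and $B_a-B_{a'}$ have rank 2. The matrix $A_a-B_b$ is nonzero and has determinant $1-1=0$, so it has rank 1.

Replace each of these matrices by the block diagonal matrix made of $r$ copies of it, padded with zeros to size $n\times n$. This multiplies all distances by $r$. ∎

## 4. The minimum principle

**Proposition 7.** *If $s>\log_23$, then $X_s$ has property (c) of Theorem 1.*

*Proof.* Write $P=P_s$. Suppose that $U$ and $f$ are as in (c), but that $f(x^0)<\inf_{\partial U}f$ for some $x^0\in U$.

**Step 1: a point of quartic growth.** The function $f$ is bounded below on the bounded set $\overline U$, because it has a subgradient at $x^0$. The polynomial $P$ is bounded on $\overline U$. So we can fix $c>0$ such that
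$$(f-cP)(x^0)<\inf_{\partial U}(f-cP).$$
This strict inequality survives the addition of any linear functional of sufficiently small norm. By Stegall's principle, there is therefore $\ell\in X_s^*$ such that $f-cP+\ell$ attains its minimum over $\overline U$ at a point $x=(x_n)\in U$.

Choose $\rho>0$ so that the open ball of radius $\rho$ about $x$ lies in $U$. For $\|h\|<\rho$ put
$$\varphi(h)=\tfrac12\bigl(f(x+h)+f(x-h)\bigr)-f(x).$$
This function is convex and nonnegative. By the minimality of $x$,
$$\varphi(h)\ge c\Bigl(\tfrac12\bigl(P(x+h)+P(x-h)\bigr)-P(x)\Bigr).$$
For $h\in E_n$, only the $n$-th summand of $P$ contributes to the right side. Hence (6), (4) and Lemma 5 give
$$\varphi(h)\ge cP(h)-\eta_n\|h\|^2\qquad(h\in E_n,\ \|h\|<\rho),\tag{8}$$
where $\eta_n=6c\kappa\Lambda\|x_n\|^2\to0$.

**Step 2: the quadratic Taylor term vanishes asymptotically.** The odd terms of the expansion of $f$ at $x$ cancel in $\varphi$. Thus, after decreasing $\rho$ if necessary,
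$$|\varphi(h)-Q(h)-R(h)|\le\omega(\|h\|)\|h\|^4\qquad(\|h\|<\rho).$$
Here $Q$ and $R$ are homogeneous polynomials of degrees 2 and 4, and $\omega$ is nondecreasing with $\omega(t)\to0$ as $t\to0$. Since $\varphi\ge0$, we have $Q\ge0$. Let $C=\sup_{\|h\|\le1}|R(h)|$.

We claim that
$$\theta_n:=\sup\{Q(h):h\in E_n,\ \|h\|=1\}\longrightarrow0.$$
Otherwise there is $\theta>0$ such that, for every $L$, we can find unit vectors $h_1,\dots,h_L$ in distinct summands with $Q(h_j)\ge\theta$. Averaging over all choices of signs gives
$$L\theta\le\sum_jQ(h_j)=\operatorname{Ave}_\pm Q\Bigl(\sum_j\pm h_j\Bigr)\le\|Q\|L^{1/2}.$$
This is impossible for large $L$, which proves the claim.

**Step 3: symmetrization.** Let $G_n$ be the finite group of linear maps of $E_n$ generated by the changes of sign of coordinates and the isometries of $M_n$. It preserves $P$ and the norm. On $E_n$ define
$$\varphi_n(h)=\frac1{|G_n|}\sum_{g\in G_n}\varphi(gh)\quad(\|h\|<\rho),\qquad R_n(h)=\frac1{|G_n|}\sum_{g\in G_n}R(gh).$$
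Each $\varphi_n$ is convex. By Step 2 and (8), for $h\in E_n$ with $\|h\|<\rho$,
$$|\varphi_n(h)-R_n(h)|\le\theta_n\|h\|^2+\omega(\|h\|)\|h\|^4,\tag{9}$$
$$\varphi_n(h)\ge cP(h)-\eta_n\|h\|^2.\tag{10}$$
By (7), for all $h\in E_n$,
$$|R_n(h)|\le CP(h).\tag{11}$$

Since $R_n$ is even in each coordinate, there is a unique symmetric array $\beta_n$ with
$$R_n(h)=\sum_{A,B\in M_n}\beta_n(A,B)\,h(A)^2h(B)^2.$$
By uniqueness, $\beta_n$ is invariant under isometries of $M_n$. Lemma 6(i) then gives $\beta_n(A,B)=b_n(d(A,B))$ for some numbers $b_n(0),\dots,b_n(n)$.

These numbers are uniformly bounded. Indeed, let $e_A$ denote a coordinate vector. Then
$$R_n(e_A)=b_n(0),\qquad R_n(e_A+e_B)=2b_n(0)+2b_n(d(A,B))\quad(A\ne B).$$
Since $P(e_A)=1$ and $P(e_A+e_B)\le4$, inequality (11) gives $|b_n(r)|\le3C$.

By diagonalization, there is a subsequence along which $b_n(r)$ converges to a limit $b(r)$ for every integer $r\ge0$. From now on, $n\to\infty$ along this subsequence.

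**Step 4: a convex quartic on the plane.** Fix $r\ge1$. For $n\ge2r$, take $\mathcal A,\mathcal B$ from Lemma 6(ii), and define a linear map $H_n:\mathbb R^2\to E_n$ by
$$H_nw=m_n^{-1/2}\bigl(w_1\mathbf 1_{\mathcal A}+w_2\mathbf 1_{\mathcal B}\bigr).$$
Counting pairs gives
$$R_n(H_nw)=\Bigl(\frac{b_n(0)}{m_n}+\frac{m_n-1}{m_n}\,b_n(2r)\Bigr)(w_1^4+w_2^4)+2b_n(r)w_1^2w_2^2.$$
Consequently
$$R_n(H_nw)\longrightarrow p_r(w):=b(2r)(w_1^4+w_2^4)+2b(r)w_1^2w_2^2.$$

The same counting formula, with $k$ in place of $b_n$, computes $P(H_nw)$. It shows that $P(H_n(1,0))\to k(2r)$. Since $k\le1$, it also shows that
$$\|H_nw\|^4\le P(H_nw)\le|w|^4,$$
where $|w|$ is the Euclidean norm.

For $t>0$, the function
$$\psi_{n,t}(w)=t^{-4}\varphi_n(tH_nw)$$
is defined and convex on the disc $|w|<\rho/t$. By (9) and $\theta_n\to0$, for fixed $t$ and $w$ in that disc,
$$\limsup_{n\to\infty}|\psi_{n,t}(w)-p_r(w)|\le\omega(t|w|)\,|w|^4.\tag{12}$$

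Fix $w,w'\in\mathbb R^2$ and $\lambda\in[0,1]$. For all small $t$,
$$\psi_{n,t}\bigl(\lambda w+(1-\lambda)w'\bigr)\le\lambda\psi_{n,t}(w)+(1-\lambda)\psi_{n,t}(w').$$
Let first $n\to\infty$ and then $t\to0$. By (12), **$p_r$ is convex**.

Next, (10) gives $\psi_{n,t}(1,0)\ge cP(H_n(1,0))-\eta_nt^{-2}$. Taking limits in the same order gives $p_r(1,0)\ge ck(2r)$. By (11), $p_r(1,0)\le Ck(2r)$. Since $p_r(1,0)=b(2r)$,
$$c\,k(2r)\le b(2r)\le C\,k(2r)\qquad(r\ge1).\tag{13}$$
The constants $c$ and $C$ do not depend on $r$.

**Step 5: the contradiction.** The coefficient of $\tau^2$ in
$$p_r(1+\tau,1-\tau)=b(2r)(2+12\tau^2+2\tau^4)+2b(r)(1-\tau^2)^2$$
is $12b(2r)-4b(r)$. It is nonnegative because $p_r$ is convex. Hence
$$b(r)\le3b(2r)\qquad(r\ge1).$$
Iterating this inequality and using (13), we obtain for every $j\ge1$
$$0<c\,k(2)\le b(2)\le3^jb(2^{j+1})\le3^jC\,k(2^{j+1})\le C\Bigl(\frac3{2^s}\Bigr)^j.$$
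The right side tends to $0$, since $2^s>3$. This is a contradiction. ∎

## 5. Proofs of the theorems and two consequences

**Proof of Theorem 2.** The first assertion was proved in Section 3.

Lemma 4, applied to each summand, gives $1\Rightarrow2$. The implication $2\Rightarrow3$ is immediate. If $P_s$ is convex, then $P_s^{1/4}$ is the Minkowski functional of the symmetric convex body $\{P_s\le1\}$. It is therefore an equivalent norm, and it is real-analytic away from $0$. Thus $2\Rightarrow4\Rightarrow5$.

It remains to show that 3 and 5 fail when $s>\log_23$. A convex separating polynomial would contradict Proposition 7 on the unit ball. Suppose that $N$ is an equivalent $T^4$-smooth norm. The convex function $N^6$ has a Taylor expansion of order 4 at every nonzero point, obtained by multiplying expansions. It also has one at $0$, since $N(h)^6=o(\|h\|^4)$. This contradicts Proposition 7 with $U=\{N<1\}$. ∎

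**Proof of Theorem 1.** As $s$ decreases to $\log_23$, the constant $\Lambda=1+8\cdot4^s(2^s-3)$ tends to $1$. Choose $s>\log_23$ with $\Lambda\le1+\varepsilon$, and take $X=X_s$ and $P=P_s$.

The inequality in (a) follows from (7). If $\chi\in C^\infty(\mathbb R)$ has compact support and $\chi(0)=1$, then $\chi\circ P$ is a $C^\infty$ bump each of whose derivatives is bounded. Hence $X$ is superreflexive, by the theorem of [6] quoted in the introduction. Part (b) follows from Theorem 2, and part (c) is Proposition 7. ∎

The first consequence is that smooth approximation on $X$ breaks down once convexity is required. In particular, the hypothesis of a $C^k$ norm in the theorem of Hájek and Talponen cannot be weakened to a $C^k$ bump when $k\ge4$.

**Corollary 8.** *Let $X$ be as in Theorem 1. Every continuous real function on $X$ is a uniform limit of real-analytic functions. However, every convex $C^4$ function $f$ on $X$ satisfies*
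$$\sup_{\|x\|\le1}\bigl|f(x)-\|x\|\bigr|\ge\tfrac12.$$
*So no such $f$ approximates the norm on the unit ball better than the constant $\frac12$ does.*

*Proof.* By Kurzweil's theorem [12], the first assertion holds on every separable Banach space with a separating polynomial. If the supremum were $\eta<\frac12$, then
$$f(0)\le\eta<1-\eta\le\inf_{\|x\|=1}f(x),$$
contrary to Theorem 1(c). ∎

The second consequence concerns forms in finitely many variables.

**Corollary 9.** *Let $\varepsilon>0$, $L\ge1$ and $D\in\mathbb N$. There is a finite-dimensional normed space on which some quartic form $P$ satisfies*
$$\|x\|^4\le P(x)\le(1+\varepsilon)\|x\|^4,$$
*but no convex form $F$ of degree $q$, with $1\le q\le D$, satisfies $\|x\|^q\le F(x)\le L\|x\|^q$ for all $x$.*

*Proof.* Let $X=X_s$ be as in the proof of Theorem 1. Suppose that each space $E_1\oplus\dots\oplus E_n$ carries such a form $F_n$. After passing to a subsequence, all the $F_n$ have the same degree $q$.

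Extend $F_n$ to $X$ by composing with the coordinate projection. By polarization, the associated symmetric $q$-linear forms are uniformly bounded. Their pointwise limit along a free ultrafilter defines a continuous convex $q$-homogeneous polynomial $F$ on $X$ with $F(x)\ge\|x\|^q$. This contradicts Theorem 1(b). ∎

## 6. What remains open

The proof uses derivatives of order four in an essential way. The Taylor terms of lower order either cancel or vanish asymptotically, and the contradiction comes from the quartic term. The argument therefore does not decide whether a separable space with a $C^2$ bump has a $C^2$ norm, or the corresponding question for $C^3$.

Among polynomial examples, degree four is the smallest possible. Suppose that a polynomial of degree at most three is separating. Its even part is then a separating quadratic form, so the space has an equivalent Hilbert norm.
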